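\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\partial}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}
\title[The Ragsdale problem on real surfaces]
{The Ragsdale problem on real algebraic surfaces, up to a linear term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A form of degree $2k$ divides a real surface of degree $\delta$ into two
halves, with $p$ and $n$ components. Up to $O(k)$, the Harnack and Petrovsky
inequalities give $p+n\le 2\delta k^2$ and $|p-n|\le\frac32\delta k^2$.
We prove that on every nonsingular surface with a real point these are the
only restrictions on $(p,n)$, again up to $O(k)$. The components of one half
can be distributed arbitrarily between the components of the surface.

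In the plane, the maximal number of even ovals of a curve of degree $2k$ lies
between $\frac74k^2-19k$ and the classical bound
$\frac74k^2-\frac94k+\frac32$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\C X\subset\C P^N$ be a nonsingular connected surface of degree $\delta$
given by real equations, and suppose that its real part $\R X$ is not empty.
Let $F$ be a real form of degree $2k$ whose zero set meets $\C X$ transversely
along a curve $\C A$. We call this curve a {\em $2k$-section} of $X$.
Its real part $\R A$ is the common boundary of
$$B_+=\{z\in\R X\ |\ F(z)\ge0\}\quad\text{and}\quad
B_-=\{z\in\R X\ |\ F(z)\le0\}.$$
We ask how many components $B_+$ and $B_-$ can have.

For $X=P^2$ this is the question of Ragsdale \cite{R} on the numbers of even
and odd ovals. She conjectured that neither number exceeds $\frac32k(k-1)+1$.
The inequalities of Harnack and Petrovsky \cite{P} give only a bound with
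leading term $\frac74k^2$. Itenberg \cite{I} disproved the conjecture, and his
examples were improved in \cite{Ha} and \cite{I2}. Brugall\'e \cite{B} showed
that $\frac74$ is the right coefficient: he constructed curves with
$\frac74k^2+O(k^{3/2})$ even ovals.

On other surfaces there is the further question of how the curve is
distributed between the components of $\R X$. Mikhalkin \cite{M} answered it
for $2$-sections of cubic surfaces. He found, in particular, that at most five
ovals bounding disjoint disks can be shared in any way between the two
components of $\R P^2\sqcup S^2$. For an arbitrary $X$ and large $k$, curves
whose number of components has order $k^2$ are constructed in \cite{A}.

This paper determines the possible numbers of components of $B_+$ and $B_-$ on
every surface $X$, with an error linear in $k$ (Theorem~\ref{pairs}). With the
same error it determines the possible distributions of the components of $B_+$
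(Theorem~\ref{distr}). For the plane it shows that the second term in the
Ragsdale problem has order exactly $k$ (Theorem~\ref{plane}).

The block of Lemma~\ref{block} is a two-sided variant of the trigonal curves
of \cite{B}, and the change of sign along a vertical line also comes from that
paper. There the Newton triangle is tiled by congruent hexagons, and the tiles
and the untiled margin together cost $k^{3/2}$ ovals. Our blocks are explicit,
and blocks of different lengths fit together. So each block runs across the
whole triangle and only $O(k)$ of them are needed. The gluing is a form of
Viro's patchworking \cite{V}; we prove the part of it that we use.

We do not find the coefficient of the linear term. For the even ovals of plane
curves it remains between $-19$ and $-\frac94$.

\section{Curves in the plane}

\subsection{Notations}
An oval of a curve of degree $2k$ in $\R P^2$ is {\em even} if it lies inside
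an even number of other ovals, and {\em odd} otherwise. If $B_-$ is the
non-orientable half of $\R P^2$, then the curve has $b_0(B_+)$ even ovals and
$b_0(B_-)-1$ odd ovals. All Betti numbers are taken over $\Z_2$.

\subsection{The maximal number of ovals}
\begin{theorem}\label{plane}
Let $p(k)$ and $n(k)$ be the maximal numbers of even and of odd ovals of a
nonsingular real plane curve of degree $2k$. Then for every $k$
\begin{gather*}
\tfrac74k^2-19k\le p(k)\le\tfrac74k^2-\tfrac94k+\tfrac32,\\
\tfrac74k^2-19k\le n(k)\le\tfrac74k^2-\tfrac94k+1.
\end{gather*}
\end{theorem}

The upper bounds are classical.

\section{Curves on arbitrary surfaces}

\subsection{Notations}
Let $X_1,\dots,X_s$ be the components of $\R X$. For a $2k$-section we put
$$p=b_0(B_+),\qquad n=b_0(B_-),\qquad p_i=b_0(B_+\cap X_i).$$
The constant $c$ in the theorems depends on $X\subset P^N$ but not on $k$.

\subsection{Classification up to a linear term}
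\begin{theorem}\label{pairs}
There is a constant $c$ such that every $2k$-section of $X$ satisfies
$$p+n\le2\delta k^2+ck,\qquad|p-n|\le\tfrac32\delta k^2+ck,$$
and every pair of integers $p,n\ge ck$ with
$$p+n\le2\delta k^2-ck,\qquad|p-n|\le\tfrac32\delta k^2-ck$$
is realized by a $2k$-section of $X$.
\end{theorem}

\begin{theorem}\label{distr}
There is a constant $c$ such that every $2k$-section of $X$ satisfies
$$p_1+\dots+p_s\le\tfrac74\delta k^2+ck,$$
and every collection of integers $p_1,\dots,p_s\ge0$ with
$$p_1+\dots+p_s\le\tfrac74\delta k^2-ck$$
is realized by a $2k$-section of $X$.
\end{theorem}

In all the curves constructed for these two theorems, $B_+$ lies in a union of
arbitrarily small disks. So for $X=P^2$ Theorem~\ref{pairs} describes the
possible numbers of even and odd ovals. For a cubic surface
$\R P^2\sqcup S^2$, Theorem~\ref{distr} says that any number of components of
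$B_+$ up to $\frac{21}4k^2-ck$ can be shared in any way between the plane and
the sphere.

\section{Auxiliary lemmas}

An {\em island} of a real function $f(x,y)$ is a compact set $K$ such that
$f<0$ on $\dd K$ and $f>0$ at some point of $K$. The interior of an island
contains a component of $\{f\ge0\}$ and a local maximum of $f$ with positive
value. An island remains an island after a perturbation of $f$ that is small
on $K$. When we count islands we always require that their interiors be
disjoint.

For an integer $m\ge2$ and positive numbers $M$, $\Lambda$ put
\begin{alignat*}{2}
a_m(x)&=\sum_{i=0}^{m-1}(-1)^i3^{-i^2}x^i,&\qquad
b_m(x)&=\prod_{i=1}^m\Bigl(x+\frac i\Lambda\Bigr),\\
a^*_m(x)&=a_m(9^{-M}x),&\qquad
b^*_m(x)&=\prod_{i=1}^m\Bigl(1+\frac x{i\Lambda}\Bigr).
\end{alignat*}

We use the following simple form of Hutchinson's criterion \cite{Hu}. Suppose
that the coefficients of $\sum_{i=0}^Dc_ix^i$ are nonzero and that
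$c_i^2\ge9|c_{i-1}c_{i+1}|$. The $i$-th term exceeds the sum of the moduli of
the others at $|x|=3|c_{i-1}/c_i|$ if $i\ge1$, and at $|x|=\frac13|c_0/c_1|$
if $i=0$. Hence all roots are real and simple, and the number of positive roots
is the number of sign changes among the coefficients. In particular $a_m$ and
$a^*_m$ have $m-1$ simple positive roots.

\begin{lemma}[cf. \cite{B}]\label{block}
Let $m,l\ge2$ and $M\ge3m$. Let $I\subset(0,\infty)$ be a segment containing
the roots of $a_m$ and $a^*_l$. For every sufficiently large $\Lambda$ there
are a real Laurent polynomial $P=\sum_{r=-1}^3\pi_r(x)y^r$ and a number
$y_0\in(0,1)$ with the following properties.
\begin{itemize}
\item[(i)] The $\pi_r$ are polynomials of degree at most $2\max(m,l)+1$.
Moreover $\pi_{-1}$ is a nonzero constant multiple of $xa_mb_m$, and $\pi_3$
is a nonzero constant multiple of $xa^*_lb^*_l$.
\item[(ii)] $P$ has $4m+2l-5$ islands. Each lies either in
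$\{x<0,\ y\ne0\}$ or in $\{x>0,\ y_0<|y|<1/y_0\}$.
\item[(iii)] For $x\in I$ we have $P<0$ at $|y|=y_0$ and at $|y|=1/y_0$, and
\begin{gather*}
P-\pi_{-1}y^{-1}<0\quad\text{for }0\le|y|\le y_0,\\
y^{-2}(P-\pi_3y^3)<0\quad\text{for }1/y_0\le|y|\le\infty.
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
Write $a,b,a^*,b^*$ for $a_m,b_m,a^*_l,b^*_l$, and let $D=3m+l-1$. Define
$R_0=\sum_{i=0}^Dc_ix^i$ by
$$|c_i|=3^{-i^2}\quad(i\le3m),\qquad
|c_{3m+i}|=3^{-9m^2-i^2-2Mi}\quad(0\le i<l),$$
where $c_i$ has sign $(-1)^i$ for $i<m$ and $(-1)^{i+1}$ for $i\ge m$. Since
$M\ge3m$, the criterion above applies. So $R_0$ has $D-1$ positive roots and
one negative root, all simple. As $R_0(0)=1$, it is negative near $-\infty$.
The first $m$ terms of $R_0$ form $a$ and the last $l$ terms form a multiple
of $x^{3m}a^*$. Thus
$$R_0=a-x^mu+x^{2m}v-\mu x^{3m}a^*,$$
where $u,v$ are polynomials of degree less than $m$ and $\mu\ne0$. Put
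\begin{gather*}
G=b+b^*y,\qquad Q=a+uy+vy^2+\mu a^*y^3,\\
R=b^{*3}\,Q(x,-b/b^*)=ab^{*3}-ubb^{*2}+vb^2b^*-\mu a^*b^3.
\end{gather*}

As $\Lambda\to\infty$ we have $b\to x^m$, $b^*\to1$ and $R\to R_0$
coefficientwise. So for large $\Lambda$ the polynomial $R$ has $D-1$
consecutive positive roots $\xi_1<\dots<\xi_{D-1}$, and
\begin{equation}\label{small}
a>0,\quad b^*>0,\quad R>0\qquad\text{on }[-m/\Lambda,-1/\Lambda].
\end{equation}
On $[-l\Lambda,-\Lambda]$ the function $b^*$ is bounded independently of
$\Lambda$, so the first three terms of $R$ are $O(\Lambda^{3m-1})$. The last
term is asymptotic to $c_Dx^D<0$. Hence for large $\Lambda$
\begin{equation}\label{large}
\mu a^*b>0,\quad R<0\qquad\text{on }[-l\Lambda,-\Lambda].
\end{equation}
Fix such a $\Lambda$. For small $t>0$ consider
$$P_t=-x\,G\,\bigl(G+t\,Q/y\bigr).$$
It satisfies (i). We shall take $P=P_t-\eta$, where $\eta>0$ is small and is
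chosen after $t$. There are three kinds of islands.

{\em Islands between the roots of $R$.} Over $[\xi_1,\xi_{D-1}]$ the curve
$G=0$ is a graph in the half-plane $y<0$. Use $(x,G)$ as coordinates near it.
Fix $G_0>0$ such that the rectangles
$$\xi_i\le x\le\xi_{i+1},\quad|G|\le G_0\qquad(1\le i\le D-2)$$
lie in $y<0$. For small $t$ we have $P_t<0$ on the sides $|G|=G_0$. On the
sides $x=\xi_i$ we have $Q=O(G)$, so $P_t=-xG^2(1+O(t))\le0$. For
$\xi_i<x<\xi_{i+1}$ the function $Q$ does not vanish at $G=0$, so $P_t$ changes
sign there. Hence these $3m+l-3$ rectangles are islands of $P$.

{\em Islands between the roots of $b$.} Let $K$ be the region between the
curves $y=0$ and $G=0$ over a segment joining consecutive roots of $b$. By
\eqref{small}, the function $yG$ is negative inside $K$, while $yG=0$ and
$Q>0$ on $\dd K$. Here $x<0$ and
$$y^2P_t=|x|\cdot yG\cdot(yG+tQ).$$
For small $t$ this is positive at a fixed interior point of $K$. It is negative
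at all interior points close enough to $\dd K$. So the interior of $K$ contains
an island. This gives $m-1$ islands.

{\em Islands between the roots of $b^*$.} Put $w=1/y$,
$\widetilde G=b^*+bw$ and $\widetilde Q=\mu a^*+vw+uw^2+aw^3$. Then for $x<0$
$$w^4P_t=|x|\cdot w\widetilde G\cdot(w\widetilde G+t\widetilde Q).$$
Let $K$ be the region between $w=0$ and $\widetilde G=0$ over a segment joining
consecutive roots of $b^*$. The function $bw\widetilde G$ is negative inside
$K$ and zero on $\dd K$. We have $b\widetilde Q=\mu a^*b$ on $w=0$ and
$b^3\widetilde Q=-R$ on $\widetilde G=0$. So $b\widetilde Q>0$ on $\dd K$ by
\eqref{large}. As before, this gives $l-1$ islands.

The total is $4m+2l-5$. Finally, $b$ and $b^*$ are positive on $I$. Choose
$y_0$, before $t$, so small that the rectangles lie in $y_0<|y|<1/y_0$ and that
$y_0<b/b^*<1/y_0$ on $I$. Then $-xG^2$ satisfies the inequalities of (iii).
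They are strict inequalities on compact sets, so they hold for $P$ when $t$ and
$\eta$ are small.
\end{proof}

\begin{lemma}\label{stack}
Let $m_0\ge m_1\ge\dots\ge m_J\ge2$, where $J\ge1$. There is a real polynomial
$\Phi(x,y)$ with at least
$$7\sum_{j=1}^{J-1}(m_j-1)+2m_0+4m_J-5$$
islands, such that each of its monomials $x^iy^r$ satisfies $i\le2m_j+1$ and
$r\le4j+5$ for some $j<J$.
\end{lemma}

\begin{proof}
Take $M=3m_0$ and one large $\Lambda$. We define blocks $P_0,\dots,P_{J-1}$.
For even $j$ let $P_j$ be given by Lemma~\ref{block} with
$(m,l)=(m_j,m_{j+1})$. For odd $j$ let $P_j=y^2P(x,1/y)$, where $P$ is given
by the lemma with $(m,l)=(m_{j+1},m_j)$. This substitution exchanges
$\pi_{-1}$ and $\pi_3$ and preserves (ii) and (iii). Denote by $y_j$ the
constant $y_0$ of the block $P_j$. Each $P_j$ has at least $2m_j+4m_{j+1}-5$
islands.

By (i), the coefficient of $y^3$ in $P_{j-1}$ is proportional to the
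coefficient of $y^{-1}$ in $P_j$. Replacing the blocks one after another by
positive multiples of $P_j(x,\pm y)$, we make these coefficients equal. Then
there are polynomials $f_1,\dots,f_{4J+1}$ such that
$$y^{4j+2}P_j=\sum_{r=4j+1}^{4j+5}f_r(x)y^r\qquad\text{for all }j.$$
Let $\nu$ be a continuous function with slope $j$ on $[4j+1,4j+5]$. For small
$\tau>0$ put
$$\Phi=\sum_r\tau^{\nu(r)}f_r(x)y^r.$$
In the $j$-th chart $y=\tau^{-j}Y$, a positive multiple of $\Phi$ tends to
$Y^{4j+2}P_j(x,Y)$ as $\tau\to0$. So the islands of all the blocks give islands
of $\Phi$, and for small $\tau$ islands from different charts are disjoint.

Further islands lie between the charts. Let $1\le j\le J-1$. The polynomial
$f_{4j+1}$ has exactly $m_j-1$ positive roots. Let $x'<x''$ be consecutive
ones, and let $\sigma$ be the sign of $f_{4j+1}$ between them. We claim that
$$K=\{x'\le x\le x'',\ \ \tau^{1-j}/y_{j-1}\le\sigma y\le\tau^{-j}y_j\}$$
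is an island of $\Phi$ for small $\tau$.

On the horizontal sides $\Phi<0$ by (iii). On the vertical sides the term with
$r=4j+1$ vanishes. In the $j$-th chart the sum of the terms with $r>4j+1$ is a
positive multiple of
$$Y^{4j+2}\bigl(P_j-f_{4j+1}Y^{-1}+O(\tau)\bigr),$$
uniformly for $|Y|\le y_j$. In the $(j-1)$-st chart the sum of the terms with
$r<4j+1$ is a positive multiple of
$$Y^{4j}\bigl(Y^{-2}(P_{j-1}-f_{4j+1}Y^3)+O(\tau)\bigr),$$
uniformly for $|Y|\ge1/y_{j-1}$. By (iii) both sums are negative on $K$. So
$\Phi<0$ on $\dd K$. If $x'<x<x''$ and $\sigma Y>0$ is small, then
$P_j(x,Y)>0$ because the term $f_{4j+1}/Y$ dominates. This proves the claim.

By (ii), these rectangles do not overlap the islands of the blocks. The number
of islands is therefore at least
$$\sum_{j=0}^{J-1}(2m_j+4m_{j+1}-5)+\sum_{j=1}^{J-1}(m_j-2),$$
which is the number in the statement.
\end{proof}

Let $W$ and $H$ be positive even integers. Give the monomial $x^iy^j$ the
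{\em weight} $i/W+j/H$. A real polynomial $\Psi$ has {\em type $(W,H)$} if $0$
is a regular value of $\Psi$ on $\R^2$ and
$$\Psi=-\alpha x^W-\beta y^H+(\text{terms of weight}<1),\qquad\alpha,\beta>0.$$
The set $\{\Psi\ge0\}$ is then compact. Let $p(\Psi)$ be the number of its
components, and let $n(\Psi)$ be the number of bounded components of
$\{\Psi\le0\}$.

\begin{lemma}\label{triangle}
For every integer $p$ with $0\le p\le\frac7{16}WH-12W-5H$ there is a polynomial
$\Psi$ of type $(W,H)$ with $p(\Psi)=p$.
\end{lemma}

\begin{proof}
Put $g(r)=W(1-r/H)$. Let $m_j$ be the largest integer with
$2m_j+1<g(4j+5)$, so that $m_j-1\ge\frac12(g(4j+5)-5)$. Apply
Lemma~\ref{stack} to those $m_j$ that are at least $2$; if there are fewer than
two of them, take $\Phi=0$. All terms of $\Phi$ have weight less than $1$.
Since the $m_j$ do not increase, the number of islands is at least
\begin{multline*}
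7\sum_{j\ge2}\max(m_j-1,0)\ge\frac78\int_{13}^\infty\max(g(r)-5,0)\,dr\\
\ge\frac78\Bigl(\frac{WH}2-13W-5H\Bigr)\ge p.
\end{multline*}
Subtract from $\Phi$ a small positive multiple of $x^W+y^H$ and add a small
generic linear function. We get a Morse function $\Psi_0$ with the same islands
and with finitely many critical values, all distinct and nonzero. As $\lambda$
goes from $0$ to $\infty$, the number of components of $\{\Psi_0\ge\lambda\}$
changes by at most one at a time and ends at $0$. So $\Psi=\Psi_0-\lambda$ is
as required for a suitable regular value $\lambda$.
\end{proof}

The next lemma carries such polynomials over to $X$. Its first step is the
usual count of jets along a flag, as for Okounkov bodies \cite{LM}.

\begin{lemma}\label{transfer}
Let $z_1,\dots,z_b\in\R X$ be distinct points. There are positive integers $e$
and $k_0$ with the following property. Let $\Psi_i$ have type $(W_i,H)$ for
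$i=1,\dots,b$, and suppose that
$$W_1+\dots+W_b\le e^2\delta H,\qquad k\ge eH/2+k_0.$$
Then there is a $2k$-section of $X$ such that $B_+$ lies in the union of
arbitrarily small disjoint open disks $U_i\ni z_i$, and $(U_i,B_+\cap U_i)$ is
homeomorphic to $(\R^2,\{\Psi_i\ge0\})$.
\end{lemma}

\begin{proof}
By the Bertini theorem, for some $e$ there is a real form $h$ of degree $e$
which cuts on $X$ a nonsingular connected curve $C$ through all the $z_i$. Let
$\gamma$ be its genus. Choose $k_0\ge2\gamma+b$ such that for $d\ge k_0$ every
section of $\mathcal O_C(d)$ is the restriction of a form. Fix a real linear
form $\ell$ not vanishing at the $z_i$, and identify a form $f$ of degree $d$
with the function $f/\ell^d$ near these points. At each $z_i$ take real
analytic coordinates $(x,y)$ with $y=h$, and use there the weights given by
$(W_i,H)$.

Let $\theta$ be $\frac12$ or $1$, and let $d\ge\theta eH+k_0$. We claim that a
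real form of degree $d$ can be given arbitrary Taylor coefficients of weight at
most $\theta$ at all the $z_i$, together with an arbitrary value at one more
point of $\R C$.

We fix the coefficients of $x^iy^j$ for $j=0,1,\dots,\theta H$ in turn. Adding
$h^jf$, where $\deg f=d-ej$, does not change the earlier coefficients, and it
changes those of step $j$ by the jets of $f|_C$. At this step there are at most
$e^2\delta(\theta H-j)+b+1$ conditions. The degree of $\mathcal O_C(d-ej)$ is at
least $e^2\delta(\theta H-j)+k_0$, which exceeds the number of conditions by at
least $2\gamma-1$. The claim follows from the Riemann--Roch theorem.

Take $\theta=\frac12$ and $d=k$. We get a form $g_1$ equal to $x^{W_i/2}$ at
each $z_i$, modulo terms of weight greater than $\frac12$. It has finitely many
other zeros on $\R C$. For each of them choose a form $g_r$ which does not
vanish there and has only terms of weight greater than $\frac12$ at the $z_i$.
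Let $q$ be a positive definite quadratic form. Then
$$F_0=h^Hq^{\,k-eH/2}+\sum_rg_r^2$$
is positive on $\R X$ away from the points $z_i$. After rescaling $y$, it
equals $\rho=x^{W_i}+y^H$ at $z_i$, modulo terms of weight greater than $1$.

After rescaling the variables of $\Psi_i$ we may assume that its terms of
weight $1$ are $-\rho$. Now take $\theta=1$ and $d=2k$. For each other term of
each $\Psi_i$ choose a form which, modulo terms of weight greater than $1$,
equals this term at $z_i$ and equals $0$ at the other marked points. Multiply
this form by $\eps^{1-w}$, where $w<1$ is the weight of the term. Add all these
forms to $-F_0$ and call the result $F_\eps$. Near $z_i$,
$$F_\eps=\eps\,\Psi_i(\eps^{-1/W_i}x,\ \eps^{-1/H}y)+E_\eps.$$
Here $E_\eps$ is a combination, with coefficients bounded for $0<\eps\le1$, of
finitely many analytic functions all of whose terms have weight greater
than~$1$. Hence $E_\eps=o(\rho)$ as $\rho\to0$, uniformly in $\eps$.

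Choose $\rho_0$ such that $\Psi_i\le-\rho/2$ for $\rho\ge\rho_0$. Choose a small
$\rho_1>0$ such that $|E_\eps|\le\rho/4$ for $\rho\le\rho_1$. Then $F_\eps<0$
for $\eps\rho_0\le\rho\le\rho_1$. Let $U_i=\{\rho<\rho_1\}$. Outside these disks
$F_\eps$ tends to $-F_0<0$. On $\{\rho\le\eps\rho_0\}$, in the rescaled
coordinates, $F_\eps/\eps$ tends to $\Psi_i$ together with its derivatives. So
for small $\eps$ the set $\{F_\eps\ge0\}$ is as required and its boundary is
nonsingular. A small perturbation of $F_\eps$ makes the complex curve
nonsingular too.
\end{proof}

\section{Proof of Theorem 1}

\subsection{Restrictions}
By the Harnack inequality a curve of degree $2k$ has at most $2k^2-3k+2$ ovals.
By the Petrovsky inequalities \cite{P}, the number of even ovals minus the
number of odd ovals lies between $-\frac32k(k-1)$ and $\frac32k(k-1)+1$. Adding
these inequalities gives the two upper bounds.

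\subsection{Constructions}
For $k\le10$ there is nothing to prove. For $k>10$ apply Lemma~\ref{stack} with
$m_j=k-4-2j$, where $J$ is chosen so that $m_J$ is $2$ or $3$. Then
$\deg\Phi\le2k-2$. Since $\sum_{j=1}^J(m_j-1)=\lfloor(k-6)^2/4\rfloor$, the
number of islands is at least
$$7\Bigl\lfloor\frac{(k-6)^2}4\Bigr\rfloor+2k-6-3m_J\ge\frac74k^2-19k.$$
Let $F$ be a small perturbation of $\Phi-\eta(x^2+y^2)^k$ that defines a
nonsingular curve of degree $2k$, where $\eta\ne0$ is small. Each island
contains a component of $B_+$, and these components have distinct outer ovals.
If $\eta>0$, the line at infinity lies in $B_-$ and all these ovals are even.
If $\eta<0$, it lies in $B_+$ and they are all odd.

\section{Proof of Theorem 2}

\subsection{Restrictions}\label{restr}
Let $\omega$ be the degree of the canonical class of $X\subset P^N$. The genus
of $\C A$ is $2\delta k^2+\omega k+1$, so the Harnack inequality gives
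$$b_0(\R A)\le2\delta k^2+\omega k+2.$$
Cap the boundary circles of $B_\pm$ with disks. The resulting closed surface
has first Betti number at most $b_1(\R X)$. Therefore
$$2b_0(B_\pm)=\chi(B_\pm)+b_0(\R A)+O(1).$$
Since $\chi(B_+)+\chi(B_-)=\chi(\R X)$, we get
\begin{equation}\label{euler}
p+n=b_0(\R A)+O(1),\qquad p-n=\chi(B_+)+O(1).
\end{equation}

Let $Y$ be the double covering $w^2=F$ of $X$. Then $\chi(\R Y)=2\chi(B_+)$ and
$$\chi(\C Y)=2\chi(\C X)+4\delta k^2+2\omega k,\qquad
\chi(\mathcal O_Y)=2\chi(\mathcal O_X)+\tfrac12(\delta k^2+\omega k).$$
By the Kodaira vanishing theorem, $Y$ and $X$ have the same irregularity. Hence
$h^{1,1}(Y)=3\delta k^2+\omega k+O(1)$. The Comessatti--Petrovsky inequality
$|\chi(\R Y)-1|\le h^{1,1}(Y)-1$ holds for every nonsingular real projective
surface (see \cite{DK}). Together with \eqref{euler} this gives
$$p+n\le2\delta k^2+\omega k+O(1),\qquad
|p-n|\le\tfrac12(3\delta k^2+\omega k)+O(1).$$

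\subsection{Constructions}
Apply Lemma~\ref{transfer} to a single point and put $\kappa=e^2\delta$. We use
polynomials of type $(\kappa H,H)$, and we write $S(H)=\kappa H^2/2$ for the
area of their Newton triangle. Such a polynomial $\Psi$ gives $2k$-sections
with
\begin{equation}\label{count}
p=p(\Psi),\qquad n=n(\Psi)+s
\end{equation}
for all $k\ge eH/2+k_0$. For the least such $k$ we have
$2\delta k^2=S(H)+O(H)$. By Lemma~\ref{triangle} and \ref{restr}, for every even
$H$ there is therefore a polynomial $\Psi_H$ of this type with
\begin{equation}\label{extremal}
p(\Psi_H)=\tfrac78S(H)+O(H),\qquad n(\Psi_H)=\tfrac18S(H)+O(H).
\end{equation}

We shall combine $\Psi_H$ with a polynomial whose ovals can be created or
removed one by one. It is a version of the Harnack curves with isolated real
points (cf. \cite{KO}). Call a nondegenerate local extremum {\em idle} if it is
a maximum with negative value or a minimum with positive value.

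\begin{lemma}\label{switch}
Let $2\le H'\le H-8$ and put $T=S(H)-S(H')$. Let $0\le\alpha\le\frac34T$ and
$0\le\beta\le\frac14T$. There is a polynomial $\Phi_1$, with terms of weight
less than $1$ and of degree at most $H-H'-4$ in $y$, such that $\Phi_1$ has at
least $\alpha-O(H)$ islands, $-\Phi_1$ has at least $\beta-O(H)$ islands, and
$\Phi_1$ has at least $T-\alpha-\beta-O(H)$ idle extrema.
\end{lemma}

\begin{proof}
For $0\le r\le H-H'-4$ put $d_r=\kappa(H-r)-1$. Let $C_r$ be the monic
Chebyshev polynomial of degree $d_r$ for the segment $[1,5]$. It has $d_r-1$
critical points in this segment, with values alternately $2$ and $-2$. Let
$\nu$ be a sequence whose second difference at $r$ is $0$ for even $r$ and
$2d_r$ for odd $r$. For small $\tau>0$ put
$$\Phi_1=-\sum_{r\text{ even}}\tau^{\nu(r)}C_r(x)\,y^r
-\sum_{r\text{ odd}}\tau^{\nu(r)}(\tau x)^{d_r}C_r\bigl(1/(\tau x)\bigr)\,y^r.$$

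Let $0<r<H-H'-4$. Suppose first that $r$ is even. The convex sequence $\nu$ is
linear on $\{r-1,r,r+1\}$ and on no larger interval. So after rescaling $y$ by
a power of $\tau$, a positive multiple of $\Phi_1$ tends to
$$-Y^r\bigl(Y^{-1}+C_r(x)+Y\bigr).$$
Now suppose that $r$ is odd, and put $x=Z/\tau$ with $Z>0$. This lowers the
exponent $\nu(j)$ by $d_j$ for each even $j$. Since $d_j$ is linear in $j$, the
new sequence has second difference $0$ at odd $j$ and $2d_j$ at even $j$. So
after the substitution $y=\tau^aZ^\kappa Y$ with a suitable $a$, a positive
multiple of $\Phi_1$ tends to
$$-Z^{\kappa H-1}Y^r\bigl(Y^{-1}+C_r(1/Z)+Y\bigr).$$

Each limit has $d_r-1$ nondegenerate extrema with value $0$, at the critical
points of $C_r$ and at $Y=\pm1$. For odd $r$ they are all maxima. For even $r$
they are alternately maxima and minima. In all we find $\frac34T+O(H)$ maxima
and $\frac14T+O(H)$ minima.

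Before choosing $\tau$, add to each $C_r$ a small polynomial of lower degree
with prescribed signs at the critical points of $C_r$. The extrema persist, and
their values acquire any signs we like. A maximum with a small positive value
lies in a small island of the function, and a minimum with a small negative
value lies in a small island of its negative. The remaining extrema are idle.
All this persists for $\Phi_1$ when $\tau$ is small, and the extrema found in
different charts are distinct.
\end{proof}

\begin{lemma}\label{approx}
There is a positive integer $c_1$ with the following property. Let $H\ge10$ be
even and put $S=S(H)$. If $p,n\ge0$, $p+n\le S$ and $|p-n|\le\frac34S$, then
some polynomial $\Psi$ of type $(\kappa H,H)$ satisfies
$$|p(\Psi)-p|\le c_1H,\qquad|n(\Psi)-n|\le c_1H.$$
\end{lemma}

\begin{proof}
We first find a polynomial $\Phi$, with terms of weight less than $1$, such that
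$\Phi$ has at least $p-O(H)$ islands, $-\Phi$ has at least $n-O(H)$ islands,
and $\Phi$ has at least $S-p-n-O(H)$ idle extrema. Since we may change the sign
of $\Phi$, assume that $p\ge n$. We can write
$$(p,n)=(p',n')+(\alpha,\beta),\qquad
0\le\alpha\le\tfrac34(S-S'),\quad0\le\beta\le\tfrac14(S-S'),$$
with $0\le S'\le S$ and $(p',n')$ chosen as follows.
\begin{itemize}
\item If $p>\frac34S$, take $S'=8(p-\frac34S)$ and
$(p',n')=(\frac78S',\frac18S')$.
\item If $n>\frac14S$, take $S'=\frac85(n-\frac14S)$ and
$(p',n')=(\frac18S',\frac78S')$.
\item Otherwise take $S'=0$ and $(p',n')=(0,0)$.
\end{itemize}
Choose an even $H'$ with $2\le H'\le H-8$ and $S(H')=S'+O(H)$. Let $\Phi_1$ be
given by Lemma~\ref{switch}, after changing $\alpha$ and $\beta$ by $O(H)$ if
necessary. Let $\Phi_2$ be $-\Psi_{H'}$ in the second case and $\Psi_{H'}$ in
the others, translated so that its zero set lies in $y>0$. Put
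$$\Phi=\Phi_1(x,y)+\eps\,y^{H-H'-2}\,\Phi_2(x,\eps y).$$
As $\eps\to+0$ this tends to $\Phi_1$. In the chart $y=Y/\eps$, a positive
multiple of it tends to $Y^{H-H'-2}\Phi_2(x,Y)$. By \eqref{extremal}, $\Phi$ is
as required for small $\eps$.

Subtract from $\Phi$ a small positive multiple of $x^{\kappa H}+y^H$ and add a
small generic affine function. We get a Morse function $\Psi$ of type
$(\kappa H,H)$ which keeps these islands and idle extrema. So
$p(\Psi)\ge p-O(H)$ and $n(\Psi)\ge n-O(H)$.

The terms of highest weight in $\Psi_x$ and $\Psi_y$ are multiples of
$x^{\kappa H-1}$ and $y^{H-1}$. Hence $\Psi$ has at most $(\kappa H-1)(H-1)$
critical points. As $\Psi\to-\infty$ at infinity, it has one more extremum than
saddle. So it has at most $S$ extrema. Each component counted by $p(\Psi)$ or
$n(\Psi)$ contains an extremum that is not idle. Therefore
$p(\Psi)+n(\Psi)\le p+n+O(H)$, and the lemma follows.
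\end{proof}

It remains to make the numbers exact. Let $\Psi$ have type $(\kappa H,H)$ and
let $1\le a\le H$. Choose a small circle $\{q=0\}$ with center $(x_0,y_0)$ on
which $\Psi\ne0$, where $q$ is a quadratic polynomial, and consider
$$q^2\,\Psi+\eps\operatorname{Re}\bigl((x-x_0)+i(y-y_0)\bigr)^a.$$
For small $\eps$, the zero set of this polynomial consists of a curve close to
$\{\Psi=0\}$ and of $a$ thin empty ovals along the circle. Subtracting a small
positive multiple of $x^{\kappa(H+6)}+y^{H+6}$ gives a polynomial of type
$(\kappa(H+6),H+6)$ and does not change the topology. This step adds $a$ to
$p(\Psi)$ if $\Psi<0$ on the circle, and adds $a$ to $n(\Psi)$ if $\Psi>0$ on
it. The other number is unchanged.

Now let $(p,n)$ be as in Theorem~\ref{pairs}, with $c$ large, and put
$$H=2\lfloor(k-k_0)/e\rfloor-24c_1.$$
Then $S(H)=2\delta k^2-O(k)$, so Lemma~\ref{approx} applies to the pair
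$(p-c_1H,\ n-s-c_1H)$. It gives $\Psi$ with $p(\Psi)\ge1$ and
$$0\le p-p(\Psi)\le2c_1H,\qquad0\le n-s-n(\Psi)\le2c_1H.$$
After at most $4c_1$ steps of the kind just described we have $p(\Psi)=p$ and
$n(\Psi)=n-s$, and $H$ has grown by at most $24c_1$. By \eqref{count}, the pair
$(p,n)$ is realized by a $2k$-section.

\section{Proof of Theorem 3}

\subsection{Restrictions}
Adding the two inequalities of \ref{restr} we get
$$p_1+\dots+p_s=p\le\tfrac74\delta k^2+\tfrac34\omega k+O(1).$$

\subsection{Constructions}
Choose a point $z_i$ on each $X_i$, and let $e$ and $k_0$ be given by
Lemma~\ref{transfer}. By increasing $c$ we may assume that $k$ is large. Put
$H=2\lfloor(k-k_0)/e\rfloor$. Let $W_i$ be the least positive even integer with
$$W_i\bigl(\tfrac7{16}H-12\bigr)\ge p_i+5H.$$
By Lemma~\ref{triangle} there is a polynomial $\Psi_i$ of type $(W_i,H)$ with
$p(\Psi_i)=p_i$. The inequality $\sum W_i\le e^2\delta H$ holds as soon as
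$$\sum_ip_i\le(e^2\delta H-2s)\bigl(\tfrac7{16}H-12\bigr)-5sH
=\tfrac74\delta k^2-O(k).$$
So for large $c$ Lemma~\ref{transfer} applies. It gives a $2k$-section with
$b_0(B_+\cap X_i)=p_i$ for all $i$.

\begin{rmk}
For the double covering $Y$ of \ref{restr} we have $b_0(\R Y)=p+O(1)$, and
\eqref{euler} gives $b_1(\R Y)=2n+O(1)$. So the maximal values of $b_0(\R Y)$
and $b_1(\R Y)$ over all $2k$-sections of $X$ are $\frac74\delta k^2+O(k)$ and
$\frac72\delta k^2+O(k)$. For $X=P^2$ the leading terms were found in \cite{B}.
\end{rmk}

\end{document}
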